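\documentclass[12pt]{amsart}

\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\Gr}{{\mathbb G}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SLSL}{{\rm SL}_2\times{\rm SL}_2}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\OQ}{\mathcal{O}_{Q}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\lie}{\mathfrak{sl}_2}
\newcommand{\wt}{\widetilde}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[]{Rationality of quotients for all representations of ${\SLSL}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14L30, 14E08, 14H50, 14J28}
\keywords{rationality problem, biform, quadratic covariant, octahedral group, $K3$ surface}

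\begin{abstract}
We show that every linear representation of ${\SLSL}$ has a rational field of invariants,
and that the moduli space of curves of bidegree $(a,b)$ on ${\proj}^1\times{\proj}^1$ is rational for all $a,b$.
When $a=b$ this holds whether or not one divides by the exchange of the two rulings.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The purpose of this article is to settle the rationality problem for the complex linear representations of ${\SLSL}$.
The irreducible ones are the spaces $V_{a,b}=V_a\otimes V_b$, where $V_d$ is the space of binary forms of degree $d$,
and ${\proj}V_{a,b}$ is the linear system $|{\OQ}(a,b)|$ on $Q={\proj}^1\times{\proj}^1$.
The quotient ${\proj}V_{a,b}/{\SLSL}$ is rational for $a=0$ by Katsylo and Bogomolov \cite{Ka1}, \cite{Ka2}, \cite{B-K}.
Shepherd-Barron obtained the cases $a=3$, $b$ even \cite{SB1} and $a=1$, $b\geq10$ even \cite{SB2}.
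Ma proved rationality whenever $a\ne b$ and $ab$ is even \cite{Ma1}, and later for $a=3$ and odd $b\geq5$ \cite{Ma2}.
To our knowledge three families have remained:
$a=b$; $a=1$ with $b$ odd; and $5\leq a<b$ with $ab$ odd.
We remove all restrictions.

\begin{theorem}\label{main}
For all $a,b\geq0$, the variety $|{\OQ}(a,b)|/{\SLSL}$ is rational.
\end{theorem}

When $a=b$, the involution $\iota$ exchanging the factors of $Q$ also acts on the linear system.

\begin{theorem}\label{main aut}
For all $a\geq1$, the variety $|{\OQ}(a,a)|/{\aut}(Q)$ is rational.
\end{theorem}

The case $a=3$ is Shepherd-Barron's theorem that the moduli space of genus $4$ curves is rational \cite{SB1}.
For $a=4$ the quotient is birational to the moduli space of $2$-elementary $K3$ surfaces of type $(2,2,0)$.
This is one of the two types, out of seventy-five, for which rationality was left open in \cite{Ma3}.

Irreducibility of the representation can be dropped as well.
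The next result extends to ${\SLSL}$ the theorem of Katsylo and Bogomolov for ${\SL}_2$ (\cite{Ka3}, \cite{B-K}).

\begin{theorem}\label{main all}
Let $k\geq0$. Every finite-dimensional representation of ${\SLSL}\times({\C}^{\times})^k$ has a rational field of invariants.
\end{theorem}

The cases of Theorem \ref{main} not covered by \cite{Ma1} all have $a\equiv b$ mod $2$.
Under this condition there are quadratic covariants
\begin{equation*}
V_{a,b}\to V_{0,4}, \qquad V_{a,b}\to V_{4,0}, \qquad V_{a,b}\to V_{2,2},
\end{equation*}
whose targets are spaces of $3\times3$ matrices.
Requiring these matrices to be diagonal, we replace ${\proj}V_{a,b}$ by an intersection of three or six quadrics,
acted on by a smaller group.
We then look for an invariant linear space in this intersection and project from it.
This brings us back to a linear action, now of a group which is easy to handle.
The center of projection is found as follows.
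\begin{itemize}
\item For $ab$ odd, it comes from a $2$-dimensional representation of the binary octahedral group inside $V_b$.
\item For $a=b$ even, it is the fixed space of a Klein $4$-group.
\item For $a=b$ odd and the group ${\aut}(Q)$, we let the center move in an equivariant family.
\end{itemize}

Octahedral slices and projections of intersections of quadrics are not new in this subject.
They go back to the work of Katsylo and Bogomolov on ${\SL}_2$ (cf.~\cite{B-K}, \cite{Do}, \cite{Ka4});
see also \cite{GHP} for the slice of diagonal matrices.
The use of $V_{1,1}$ to obtain stable rationality appears in \cite{Ma2}.
We quote from \cite{Ma1} the case $a\neq b$, $ab$ even of Theorem \ref{main},
and from \cite{SB1} the case $a=3$ of Theorem \ref{main aut}.

The method is set up in \S\ref{sec: method}.
Odd bidegrees are treated in \S\ref{sec: odd} and the bidegrees $(a,a)$ in \S\ref{sec: diagonal},
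which finishes Theorems \ref{main} and \ref{main aut}.
Theorem \ref{main all} is deduced in \S\ref{sec: reducible}.

\section{Intersections of quadrics}\label{sec: method}

After recalling some tools in \S\ref{ssec: tools}, we describe the method in \S\ref{ssec: general}
and the covariants to which it applies in \S\ref{ssec: covariants}.
Two auxiliary lemmas are proved in \S\ref{ssec: auxiliary}.

\subsection{Standard tools}\label{ssec: tools}

Put $G={\PGL}_2\times{\PGL}_2$, so that ${\aut}(Q)=G\rtimes\langle\iota\rangle$.
If $N$ is a subgroup of ${\PGL}_2$ or of ${\aut}(Q)$, then $\wt{N}$ denotes its inverse image in
${\SL}_2$ or in $({\SLSL})\rtimes\langle\iota\rangle$.
For $N\subset{\PGL}_2$ we write $\Delta N\subset G$ for the diagonal copy.
All quotients are rational quotients, and $\sim$ means birational equivalence.
General references are \cite{Do} and \cite{P-V}.

Let a group $\Gamma$ act on an irreducible variety $X$.
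An irreducible subvariety $Y$, stable under a subgroup $N$, is a \textit{$(\Gamma,N)$-slice}
if it has a dense open set $Y^{\circ}$ such that $\Gamma Y^{\circ}$ is dense in $X$ and
$\gamma Y^{\circ}$ meets $Y$ only for $\gamma\in N$.
Then $(X\times X')/\Gamma\sim(Y\times X')/N$ for every irreducible $\Gamma$-variety $X'$.
For example, ${\proj}V_{1,1}$ contains ${\PGL}_2$ as an open orbit,
and the identity is a $(G,\Delta{\PGL}_2)$-slice.

An action is \textit{almost free} if general points have trivial stabilizer.
If $N$ acts almost freely on $X$, the \textit{no-name lemma} (see \cite{CGR}) says that an $N$-linearized vector bundle on $X$
is generically trivialized by invariant rational sections.
Hence the quotient of the bundle, of its projectivization, or of an invariant affine subbundle
is birational to the product of $X/N$ with an affine space.
In particular, let $E_1,E_2$ be representations of $\wt{N}$ on which $\Ker(\wt{N}\to N)$ acts by one and the same character.
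If $N$ acts almost freely on ${\proj}E_1$, the bundle $E_2\otimes{\sheaf}_{{\proj}E_1}(1)$ gives
\begin{equation}\label{eqn: no-name}
\begin{split}
{\proj}(E_1\oplus E_2)/N &\sim {\C}^{\dim E_2}\times({\proj}E_1/N), \\
({\proj}E_1\times{\proj}E_2)/N &\sim {\C}^{\dim E_2-1}\times({\proj}E_1/N).
\end{split}
\end{equation}

We also use the following facts.
\begin{itemize}
\item[(R1)] Every representation of ${\SL}_2\times({\C}^{\times})^k$ has a rational quotient
(\cite{Ka1}, \cite{Ka2}, \cite{Ka3}, \cite{B-K}; see \cite[Theorem 2.12]{P-V}).
\item[(R2)] So does every representation of a connected solvable group \cite{Mi}, and of a group of diagonal matrices.
\item[(R3)] If a torus $T$ acts birationally on $X$, then $X\sim{\C}^m\times(X/T)$ for some $m$ \cite{Ro}.
\item[(R4)] Unirational varieties of dimension $\leq2$ are rational.
\end{itemize}

\subsection{A general method}\label{ssec: general}

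Let $V=V_{a,b}$, and let $\Gamma$ be $G$, or possibly ${\aut}(Q)$ if $a=b$.
Let $q\colon V\to W$ be an equivariant homogeneous quadratic map to a representation $W$ of $\Gamma$.
Suppose that a linear subspace $S\subset W$ of codimension $r$ is a $(\Gamma,N)$-slice, with $N$ reductive.
The cone $Z=q^{-1}(S)$ is defined by $r$ quadratic forms $q_i(v)=\beta_i(v,v)$, with $\beta_i$ symmetric bilinear.

\begin{lemma}\label{slice}
Assume that $\lambda\circ q$ has rank $\geq\max\{\dim W,\,2r+1\}$ for every nonzero $\lambda\in W^{\vee}$.
Then $Z$ is irreducible of codimension $r$, and ${\proj}V/\Gamma\sim{\proj}Z/N$.
\end{lemma}

\begin{proof}
Let $n=\dim V$.
The differential of $q$ fails to be surjective at $v$ exactly when $v$ is in the kernel of some $\lambda\circ q$ with $\lambda\ne0$.
These kernels sweep out a set of dimension at most $(\dim W-1)+(n-\dim W)<n$. So $q$ is dominant.

In the same way, the locus where $dq_1,\dots,dq_r$ are dependent has dimension at most $(r-1)+(n-2r-1)=n-r-2$.
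As each component of $Z$ has dimension $\geq n-r$, we see that $Z$ is a complete intersection, regular in codimension $1$.
It is therefore normal. A cone is connected, so $Z$ is irreducible.

By dominance a general orbit in $V$ meets $q^{-1}(S^{\circ})$, which is thus a dense open set of $Z$.
It follows that ${\proj}Z$ is a $(\Gamma,N)$-slice.
\end{proof}

Let $L$ be a linear subspace contained in $Z$.
We call $v\in V$ \textit{$L$-regular} if the $r$ linear forms $\beta_i(v,\cdot)|_L$ are independent.
This is an open condition which depends only on $v$ modulo $L$.

\begin{lemma}\label{projection}
Assume that $Z$ is irreducible, and that $V=L\oplus L'$ as an $\wt{N}$-representation with $L\subset Z$.
If an $L$-regular vector exists and $N$ acts almost freely on ${\proj}L'$, then
\begin{equation*}
{\proj}Z/N\sim{\C}^{\dim L-r}\times({\proj}L'/N).
\end{equation*}
\end{lemma}

\begin{proof}
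For $l\in L$ we have
\begin{equation}\label{eqn: linear}
q_i(v+l)=q_i(v)+2\beta_i(v,l).
\end{equation}
Thus, over the open set of $L$-regular points of ${\proj}L'$, the variety ${\proj}Z$ cuts out
an invariant affine subbundle of corank $r$ in the vector bundle ${\proj}V\backslash{\proj}L\to{\proj}L'$.
This subbundle is open in ${\proj}Z$, hence dense. Now apply the no-name lemma.
\end{proof}

\subsection{Application to $V_{a,b}$}\label{ssec: covariants}

Let $e_1,e_2,e_3\in{\lie}$ be the Pauli matrices, and put $e_{\pm}=e_1\pm\sqrt{-1}e_2$,
so that $[e_3,e_{\pm}]=\pm2e_{\pm}$.
The adjoint action in this basis identifies ${\PGL}_2$ with ${\rm SO}_3$.
Let $O\simeq{\Sym}_4$ be the subgroup of signed permutation matrices in ${\rm SO}_3$,
and $K\subset O$ the Klein $4$-group of diagonal matrices.
Then $O/K={\Sym}_3$, and $\wt{K}$ is the quaternion group.
The group $K$ acts on $e_i$ by a character $\chi_i\ne1$, and $\chi_1\chi_2=\chi_3$.
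Every nontrivial normal subgroup of $O$ contains $K$.

The space $V_d$ has a nondegenerate invariant form $\langle\,,\rangle$, symmetric for even $d$ and alternating for odd $d$.
The $e_i$ act on $V_d$ as skew-adjoint operators, and products of the $e_i$ will mean compositions of these operators.
Assume $a\equiv b$ mod $2$, so that the product form on $V_{a,b}$ is symmetric.
For $v\in V_{a,b}$ we define three $3\times3$ matrices:
\begin{align*}
q'(v) &= \text{the traceless part of } \bigl(\langle v,((e_ie_j+e_je_i)\otimes1)v\rangle\bigr)_{i,j}, \\
q''(v) &= \text{the traceless part of } \bigl(\langle v,(1\otimes(e_ie_j+e_je_i))v\rangle\bigr)_{i,j}, \\
q'''(v) &= \bigl(\langle v,(e_i\otimes e_j)v\rangle\bigr)_{i,j}.
\end{align*}
These are covariants with values in $V_{4,0}$, $V_{0,4}$, $V_{2,2}$.
Here $V_4$ is realized as the space of traceless symmetric matrices,
and $V_{2,2}$ as the space of all matrices $x$, with $(g,g')\in G$ acting by $gxg'^{-1}$.
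For $a=b$, the involution $\iota$ exchanges $q'$ with $q''$ and transposes $q'''$.

A general symmetric matrix is diagonalized by ${\rm SO}_3$, uniquely up to $O$.
Applying this to $x\,{}^tx$ and ${}^tx\,x$, we find that the diagonal matrices form a $(G,N_1)$-slice of $V_{2,2}$, where
\begin{equation*}
N_1=\{(g,g')\in O\times O \;|\; gK=g'K\}.
\end{equation*}
Put $h_k=e_ie_j+e_je_i$ for $\{i,j,k\}=\{1,2,3\}$.
Taking for $S$ the diagonal matrices, we obtain the following three settings.
The last column lists the self-adjoint operators $D$ such that $Z$ is defined by $\langle v,Dv\rangle=0$.
\begin{equation*}
\begin{array}{c|c|c|c|c}
 & \Gamma & q & N & D \\ \hline
{\rm (I)} & G & q'' & {\PGL}_2\times O & 1\otimes h_k \\
{\rm (II)} & {\aut}(Q) & (q',q'') & (O\times O)\rtimes\langle\iota\rangle & h_k\otimes1,\ 1\otimes h_k \\
{\rm (III)} & G \text{ or } {\aut}(Q) & q''' & N_1 \text{ or } N_1\rtimes\langle\iota\rangle & e_i\otimes e_j\ (i\ne j)
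\end{array}
\end{equation*}

\begin{proposition}\label{three slices}
Assume $(a+1)(b-1)\geq7$ in {\rm (I)}, and $a=b\geq4$ in {\rm (II)} and {\rm (III)}.
Then $Z$ is irreducible, of codimension $3$, $6$, $6$ respectively, and ${\proj}V_{a,b}/\Gamma\sim{\proj}Z/N$.
\end{proposition}

\begin{proof}
The locus in ${\proj}W^{\vee}$ where the rank of $\lambda\circ q$ is smallest is closed and $G$-stable.
By Borel's fixed point theorem it contains a highest weight line.
These lines correspond to the operator $1\otimes e_+^2$ in (I), to $e_+^2\otimes1$ and $1\otimes e_+^2$ in (II),
and to $e_+\otimes e_+$ in (III).
So the smallest ranks are $(a+1)(b-1)$, $a^2-1$, $a^2$.
Lemma \ref{slice} requires $7$, $13$, $13$.
\end{proof}

\subsection{Two lemmas}\label{ssec: auxiliary}

A nontrivial linear algebraic group has a nontrivial element which is unipotent or of finite order.
In $G$ and in ${\PGL}_2\times O$ such elements form countably many conjugacy classes.
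Hence an action of one of these groups is almost free as soon as
\begin{equation}\label{eqn: criterion}
{\rm codim}\,{\rm Fix}(\gamma) > \dim(\text{conjugacy class of }\gamma) \quad \text{for all } \gamma\ne1.
\end{equation}
Nontrivial conjugacy classes of ${\PGL}_2$ have dimension $2$.

\begin{lemma}\label{almost free}
Let $a\geq1$.
\begin{enumerate}
\item If $b\geq\max\{a,3\}$ and $(a,b)\ne(1,3)$, then $G$ acts almost freely on ${\proj}V_{a,b}$.
\item Let $R$ be a representation of $\wt{O}$ inducing a faithful action of $O$ on ${\proj}R$.
If $a\geq3$ or $\dim R\geq3$, then ${\PGL}_2\times O$ acts almost freely on ${\proj}(V_a\otimes R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma=(g,g')$, and put $R=V_b$ in case (1).
If $g\ne1$, the eigenspaces of a lift of $g$ on $V_a$ have codimension $\geq\lceil a/2\rceil$.
Writing $g'$ in triangular form, we see that those of $\gamma$ on $V_a\otimes R$ have codimension $\geq\lceil a/2\rceil\dim R$.
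In (2) this exceeds $2$, while for $g=1$ the class of $\gamma$ is finite. So \eqref{eqn: criterion} holds.

In (1) the codimension is $\geq b+1$ if $g\ne1$, and by symmetry it is $\geq2(a+1)$ if $g'\ne1$.
Both numbers are $\geq4$, and at least one is $>4$.
\end{proof}

\begin{lemma}\label{S4}
If $R$ is a representation of $O$ on which $K$ acts nontrivially, then ${\proj}R/O$ and $R/O$ are rational.
\end{lemma}

\begin{proof}
There is an irreducible summand $T\subset R$ of dimension $3$, and $O$ acts faithfully on ${\proj}T$.
Use \eqref{eqn: no-name}, (R4) and (R3).
\end{proof}

\section{Odd bidegrees}\label{sec: odd}

Here we prove Theorem \ref{main} for odd $a\leq b$.
The quotient is a point for $(a,b)=(1,1)$.
After a preparation in \S\ref{ssec: octahedral}, we treat $b\geq5$ in \S\ref{ssec: b>4},
and the cases $(3,3)$ and $(1,3)$ in \S\ref{ssec: (3,3)} and \S\ref{ssec: (1,3)}.
In this section $N={\PGL}_2\times O$, and $Z$ is as in the setting (I).

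\subsection{Binary forms of odd degree}\label{ssec: octahedral}

Let $d\geq3$ be odd and write $U=V_1$.
This is the only irreducible representation of $\wt{K}$ on which $-1$ acts nontrivially.
Therefore, as a representation of $\wt{O}$,
\begin{equation*}
V_d=U\otimes M, \qquad M={\Hom}_{\wt{K}}(U,V_d),
\end{equation*}
where $M$ is a representation of ${\Sym}_3$ of dimension $(d+1)/2$.
The form on $V_d$ is the product of the form on $U$ with a nondegenerate invariant symmetric form on $M$.
The group $K$ acts on $h_k$ by $\chi_k$, and the $\chi_k$-eigenspace of ${\End}(U)$ is ${\C}e_k$. Hence
\begin{equation*}
h_k=e_k\otimes c_k, \qquad c_k\in{\End}(M).
\end{equation*}
Since $h_k$ is self-adjoint and $e_k$ is skew-adjoint, $c_k$ is skew-adjoint. In particular,
\begin{equation}\label{eqn: isotropic}
\langle U\otimes m,\; h_k(U\otimes m)\rangle=0 \qquad \text{for every } m\in M.
\end{equation}

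\begin{lemma}\label{plane}
If $d\geq5$, there is an ${\Sym}_3$-stable line ${\C}m_0\subset M$ with $\langle m_0,m_0\rangle\ne0$.
It satisfies $c_km_0\ne0$ for $k=1,2,3$.
\end{lemma}

\begin{proof}
An element of order $6$ in $\wt{O}$ has trace $1$ on $U$, and trace $\sin\frac{(d+1)\pi}{3}/\sin\frac{\pi}{3}\geq-1$ on $V_d$.
So a $3$-cycle has trace $\geq-1$ on $M$.
As $\dim M\geq3$, the space $M$ cannot be a multiple of the $2$-dimensional irreducible representation.
Thus it contains a character of ${\Sym}_3$.
The form is nondegenerate on the corresponding isotypic component, which gives $m_0$.

The group $O$ permutes the lines ${\C}h_k$ transitively.
So if one $h_k$ kills $U\otimes m_0$, all of them do, and so do the operators
$h_2\pm\sqrt{-1}h_1=e_3e_{\pm}+e_{\pm}e_3$.
These act on a vector of weight $w$ as $(2w\pm2)e_{\pm}$.
Their kernels are spanned by the vectors of weights $d,-1$ and of weights $-d,1$ respectively,
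and hence meet only in $0$. This is a contradiction.
\end{proof}

For $d\geq5$ we fix such an $m_0$ and put $M'=m_0^{\perp}$. We get an orthogonal $\wt{O}$-decomposition
\begin{equation}\label{eqn: B}
V_d=B\oplus B', \qquad B=U\otimes m_0, \quad B'=U\otimes M'.
\end{equation}

\begin{lemma}\label{regular odd}
Let $A'$ be a vector space with a nondegenerate alternating form, and $A\subset A'$ a subspace of dimension $\geq2$.
For general $w\in A'\otimes B'$, the three linear forms $\langle(1\otimes h_k)w,\cdot\rangle$ are independent on $A\otimes B$.
\end{lemma}

\begin{proof}
It suffices to find one such $w$.
The $c_km_0$ are nonzero vectors of $M'$, so some $m\in M'$ has $\langle c_km,m_0\rangle\ne0$ for all $k$.
Choose $x_1,x_2\in A'$ which define independent linear forms on $A$, and a basis $u_1,u_2$ of $U$.
Put $w=(x_1\otimes u_1+x_2\otimes u_2)\otimes m$.
On $A\otimes B\simeq A\otimes U$, the combination of our three forms with coefficients $\alpha_k$ is the pairing with
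\begin{equation*}
x_1\otimes\xi u_1+x_2\otimes\xi u_2, \qquad \xi=\sum_k\alpha_k\langle c_km,m_0\rangle e_k.
\end{equation*}
It vanishes only if $\xi=0$, that is, only if all $\alpha_k=0$.
\end{proof}

\subsection{The case $b\geq5$}\label{ssec: b>4}

Decompose $V_b$ as in \eqref{eqn: B} and take $L=V_a\otimes B$.
By \eqref{eqn: isotropic} we have $L\subset Z$, and Lemma \ref{regular odd} provides an $L$-regular vector.
The group $N$ acts almost freely on ${\proj}(V_a\otimes B')$ by Lemma \ref{almost free} (2).
Hence Proposition \ref{three slices} and Lemma \ref{projection} give
\begin{equation}\label{eqn: odd reduction}
{\proj}V_{a,b}/G\sim{\C}^{2a-1}\times({\proj}(V_a\otimes B')/N).
\end{equation}
For $a\geq3$ the right side is rational by the next lemma.

\begin{lemma}\label{stable}
Let $a\geq3$ be odd and let $R$ be $B'$ or $U$. Then ${\C}^3\times({\proj}(V_a\otimes R)/N)$ is rational.
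\end{lemma}

\begin{proof}
By Lemma \ref{almost free} (2) and \eqref{eqn: no-name}, this variety is birational to
$({\proj}(V_a\otimes R)\times{\proj}V_{1,1})/N$.
The group $N$ has an open orbit in ${\proj}V_{1,1}$ with stabilizer $\Delta O$,
so we obtain ${\proj}(V_a\otimes R)/\Delta O$.
Since $a$ is odd, $V_a\otimes R$ is a linear representation of $\Delta O$.
Its restriction to $\Delta K$ contains $U\otimes U$, so Lemma \ref{S4} applies.
\end{proof}

Now let $a=1$. Then \eqref{eqn: odd reduction} reads
${\proj}V_{1,b}/G\sim{\C}\times({\Gr}(1,{\proj}B')/O)$, where ${\Gr}(1,\cdot)$ is the Grassmannian of lines.
Let $\Theta$ be the $2$-dimensional irreducible representation of ${\Sym}_3$.
As $O$ acts faithfully on ${\Gr}(1,{\proj}B')$, the no-name lemma shows that
\begin{equation*}
{\proj}V_{1,b}/G\sim\bigl({\proj}\Theta\times{\Gr}(1,{\proj}(U\otimes M'))\bigr)/O.
\end{equation*}
Since ${\Sym}_3$ acts faithfully on ${\proj}\Theta$, the bundle ${\proj}\Theta\times M'$ is generically trivialized by invariant sections.
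So we may replace $U\otimes M'$ by $U^{\oplus n}$, where $n=\dim M'\geq2$.
The graphs of linear maps $U\to U^{\oplus n-1}$ form an invariant open set of ${\Gr}(1,{\proj}U^{\oplus n})$. Therefore
\begin{equation*}
{\proj}V_{1,b}/G\sim({\proj}\Theta\times{\End}(U)^{\oplus n-1})/O\sim{\C}\times({\End}(U)^{\oplus n-1}/O),
\end{equation*}
and this is rational by Lemma \ref{S4}.

\subsection{The case $(a,b)=(3,3)$}\label{ssec: (3,3)}

We have $V_{3,3}=R\otimes M$ with $R=V_3\otimes U$ and $\dim M=2$.
Consider the alternating forms $\omega_k(\psi,\psi')=\langle\psi,(1\otimes e_k)\psi'\rangle$ on $R$.
The $c_k$ are nonzero and skew-adjoint. So for a basis $m_1,m_2$ of $M$ we have
\begin{equation*}
Z=\{\psi_1\otimes m_1+\psi_2\otimes m_2 \;|\; \omega_k(\psi_1,\psi_2)=0,\ k=1,2,3\}.
\end{equation*}
This is irreducible of dimension $13$ by Proposition \ref{three slices}, whereas the tensors of rank $\leq1$ in $R\otimes M$ have dimension $9$.
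Hence the variety $I\subset{\Gr}(1,{\proj}R)$ of planes in $R$ isotropic for all $\omega_k$ is irreducible of dimension $9$,
and ${\proj}Z\sim{\proj}(\mathcal{E}\otimes M)$ equivariantly, where $\mathcal{E}\to I$ is the universal subbundle.

We claim that $N$ acts almost freely on $I$.
By the argument of Lemma \ref{almost free}, the eigenspaces of any $\gamma\ne1$ on $R$ have dimension $\leq4$.
The same bound holds on the quotient of $R$ by an eigenline $\ell$, as one sees by comparing cokernels.
A $\gamma$-stable plane is given by an eigenline $\ell$ and an eigenline in $R/\ell$.
So ${\rm Fix}(\gamma)$ has dimension $\leq6$, and \eqref{eqn: criterion} holds.

The no-name lemma now trivializes $M$ over $I$.
Thus ${\proj}Z$ is equivariantly birational to ${\proj}(\mathcal{E}^{\oplus2})$, and hence to the irreducible variety
\begin{equation*}
\{[\psi_1,\psi_2]\in{\proj}(R\oplus R) \;|\; \omega_k(\psi_1,\psi_2)=0,\ k=1,2,3\}.
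\end{equation*}
If $\psi_1\in V_3\otimes U$ has rank $2$, these are three independent linear conditions on $\psi_2$.
So the projection to $[\psi_1]\in{\proj}R$ is birationally an $N$-linearized vector bundle of rank $5$.
By Lemma \ref{almost free} (2) we get ${\proj}V_{3,3}/G\sim{\C}^5\times({\proj}R/N)$,
which is rational by Lemma \ref{stable}.

\subsection{The case $(a,b)=(1,3)$}\label{ssec: (1,3)}

Rationality here follows from (R1) and the next lemma, which will be needed again in \S\ref{sec: reducible}.
It is an instance of the double bundle method of \cite{B-K}.

\begin{lemma}\label{(1,3)}
The space ${\proj}V_{1,3}$ has a $(G,\Delta{\PGL}_2)$-slice isomorphic to ${\proj}V_4$.
\end{lemma}

\begin{proof}
Let $T\colon V_{1,3}\times V_{1,1}\to V_{0,2}$ be a nonzero equivariant bilinear map.
By irreducibility its left and right kernels are zero.
Under the diagonal ${\SL}_2$ we have $V_{1,3}=V_4\oplus V_2$ and $V_{1,1}={\C}\delta\oplus V_2$.
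It follows that $\Ker T(\cdot,\delta)=V_4$, and then that $T\colon V_4\times V_2\to V_2$ is nonzero.
The latter map is thus a multiple of the action of traceless symmetric matrices on ${\C}^3$.
So $\Ker T(f,\cdot)={\C}\delta$ for general $f\in V_4$.
Therefore $v\mapsto\Ker T(v,\cdot)$ is an equivariant rational map ${\proj}V_{1,3}\dashrightarrow{\proj}V_{1,1}$,
whose fiber over $[\delta]$ is a dense open set of ${\proj}V_4$.
The point $[\delta]$ has an open orbit and stabilizer $\Delta{\PGL}_2$.
\end{proof}

\section{The bidegrees $(a,a)$}\label{sec: diagonal}

It remains to prove Theorem \ref{main} for even $a=b$, and Theorem \ref{main aut}.
For $a=1$ the quotients are points.
For $a=2$ they are surfaces, because of the slice of diagonal matrices, and (R4) applies.
The case $a=3$ of Theorem \ref{main aut} is in \cite{SB1}.
So we assume $a\geq4$.

\subsection{The case of even $a$}\label{ssec: even}

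We use the setting (III), treating both groups at once.
Decompose $V_a=A_0\oplus A_1\oplus A_2\oplus A_3$, where $K$ acts trivially on $A_0$ and by $\chi_i$ on $A_i$.
This sum is orthogonal, and $O$ permutes $A_1,A_2,A_3$.
An involution has trace $(-1)^{a/2}$ on $V_a$, so for $i\geq1$
\begin{equation*}
\dim A_i=\tfrac{1}{4}(a+1-(-1)^{a/2}), \qquad \dim A_0=\dim A_i+(-1)^{a/2}.
\end{equation*}
Below $\{i,j,k\}=\{1,2,3\}$.
The operator $e_i$ maps $A_0$ and $A_i$ into each other, and likewise $A_j$ and $A_k$.
Its kernel on $V_a$ is the line spanned by the $(a/2)$-th power of the quadratic form corresponding to $e_i\in{\lie}\simeq V_2$.
This line lies in $A_0$ or $A_i$. Hence $e_i\colon A_j\to A_k$ is bijective.

Write $A_{st}=A_s\otimes A_t$, and let
\begin{equation*}
L=A_{00}\oplus A_{11}\oplus A_{22}\oplus A_{33}
\end{equation*}
be the fixed space of $\Delta K$.
Since $\Delta K$ is normal in $N$, the decomposition $V_{a,a}=L\oplus L^{\perp}$ is $N$-stable.
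The operators $D_{ij}=e_i\otimes e_j$ map $L$ into $L^{\perp}$, so that $L\subset Z$.

\begin{lemma}\label{regular even}
There is an $L$-regular vector.
\end{lemma}

\begin{proof}
Let $p\colon V_{a,a}\to L$ be the orthogonal projection.
We look for $v=\sum v_{st}$, $v_{st}\in A_{st}$, such that the six vectors
\begin{equation*}
p(D_{ij}v)=D_{ij}v_{ij}+D_{ij}v_{ji}+D_{ij}v_{0k}+D_{ij}v_{k0}
\end{equation*}
are independent. The four terms lie in $A_{00}$, $A_{kk}$, $A_{ii}$, $A_{jj}$ respectively.

Let $a\geq6$, so that $\dim A_{kk}\geq4$. Take $v_{0k}=v_{k0}=0$.
Since $D_{ij}\colon A_{ji}\to A_{kk}$ is bijective, the six vectors $D_{ij}v_{ji}$ can be prescribed at will.
There are two of them in each $A_{kk}$, and we choose them independent.

Let $a=4$. In the matrix model of $V_4$, the space $A_0$ consists of the diagonal matrices,
and $A_i$ is spanned by $t_i=\epsilon_{jk}+\epsilon_{kj}$, where $\epsilon_{jk}$ are the matrix units.
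Up to a nonzero scalar, $e_i$ is the commutator with $\epsilon_{jk}-\epsilon_{kj}$.
Thus $u_i=e_it_i$ is a nonzero multiple of $\epsilon_{jj}-\epsilon_{kk}$, and any two of $u_1,u_2,u_3$ are independent.
Choose $x\in A_0$ with distinct diagonal entries, so that $e_ix\ne0$ for all $i$, and put
\begin{equation*}
v=x\otimes t_2+x\otimes t_3+t_2\otimes t_3+t_3\otimes t_2+t_1\otimes t_3.
\end{equation*}
Then $p(D_{12}v)$ spans $A_{11}$ and $p(D_{21}v)$ spans $A_{22}$.
Modulo $A_{11}\oplus A_{22}$, the vectors $p(D_{31}v)$, $p(D_{13}v)$, $p(D_{23}v)$, $p(D_{32}v)$ are nonzero multiples of
\begin{equation*}
t_3\otimes t_3, \quad u_1\otimes u_3, \quad u_2\otimes u_3, \quad u_3\otimes u_2,
\end{equation*}
which are independent.
\end{proof}

For any even $a\geq4$, choose an irreducible $O$-summand of $A_1\oplus A_2\oplus A_3$.
It has a basis $t_1,t_2,t_3$ with $t_i\in A_i$.
The six vectors $t_i\otimes t_j$, $i\ne j$, span an $N$-stable subspace $R\subset L^{\perp}$.
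The action of $N$ on ${\proj}R$ is faithful.
Indeed, an element acting trivially fixes the six coordinate points, and so is some $(g,g')\in K\times K$.
Then $\chi_i(g)\chi_j(g')$ takes the same value for all $i\ne j$, which forces $g=g'=1$.

Since $\dim L^{\perp}\geq18$, Proposition \ref{three slices}, Lemma \ref{projection} and \eqref{eqn: no-name} give
\begin{equation*}
{\proj}V_{a,a}/\Gamma\sim{\C}^{\dim L-6}\times({\proj}L^{\perp}/N)\sim{\C}^m\times({\proj}R/N), \qquad m\geq12.
\end{equation*}
The group $N$ also acts faithfully on $\mathfrak{g}={\lie}\oplus{\lie}$.
The no-name lemma for the two projections of $\mathfrak{g}\times{\proj}R$ yields
${\C}^6\times({\proj}R/N)\sim{\C}^5\times(\mathfrak{g}/N)$.
So the following lemma completes the case of even $a$.

\begin{lemma}
The quotient $\mathfrak{g}/N$ is rational.
\end{lemma}

\begin{proof}
Let $x_1,x_2,x_3$ be the coordinates on ${\lie}$.
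The $K$-invariant field is generated by the $x_i^2$ and $x_1x_2x_3$, hence by the three functions $y_i=x_jx_k/x_i$.
An element $\sigma\in O/K$ sends $y_i$ to ${\rm sgn}(\sigma)y_{\sigma(i)}$.
Thus $\mathfrak{g}/(K\times K)$ is birational to a linear representation of $N/(K\times K)$,
which is ${\Sym}_3$ or ${\Sym}_3\times\langle\iota\rangle$.
The $(-1)$-eigenspace of $\iota$ contains a copy of $\Theta$, and this is a faithful summand of dimension $2$.
We conclude by the no-name lemma and (R4).
\end{proof}

\subsection{The case of odd $a$}\label{ssec: odd aut}

Let $a\geq5$ be odd. We use the setting (II), so $N=(O\times O)\rtimes\langle\iota\rangle$.
Decompose $V_a$ as in \eqref{eqn: B}.
Put $V'=B'\otimes B'$, and let $V''$ be its orthogonal complement, of dimension $4a$.
The group $N$ acts faithfully on $Y={\proj}V'$ and on ${\proj}V_{1,1}$, since it does so on their Segre subvarieties.

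Let $N$ act on $M'\oplus M'$ factorwise, with $\iota$ exchanging the summands.
For $\mu=(m_1,m_2)\in M'\oplus M'$ with $m_1,m_2\ne0$, we set $B_i=U\otimes m_i\subset B'$ and
\begin{equation*}
L_{\mu}=(B_1\otimes B)\oplus(B\otimes B_2)\subset V''.
\end{equation*}
Then $\dim L_{\mu}=8$, and $\gamma L_{\mu}=L_{\gamma\mu}$ for $\gamma\in N$.

\begin{lemma}\label{moving}
We have $L_{\mu}\subset Z$, and a general $w\in V'$ is $L_{\mu}$-regular.
\end{lemma}

\begin{proof}
By \eqref{eqn: isotropic}, each of the two summands of $L_{\mu}$ is isotropic for the six forms defining $Z$.
They are orthogonal to each other for these forms, because $B$ is orthogonal to $B_1$ and $B_2$.

For $w\in V'$, the three linear forms $\langle(1\otimes h_k)w,\cdot\rangle$ vanish on $B\otimes B_2$.
For general $w$ they are independent on $B_1\otimes B$, by Lemma \ref{regular odd} with $A=B_1$ and $A'=B'$.
The same holds for the forms $\langle(h_k\otimes1)w,\cdot\rangle$ with the two summands exchanged.
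\end{proof}

Fix one such $\mu_0$, and an $L_{\mu_0}$-regular $w_0\in V'$ such that $y_0=[w_0]$ has trivial stabilizer in $N$.
Take a rational function $f$ on $Y$ with value $1$ at $y_0$ and $0$ at the other points of $Ny_0$. Then
\begin{equation*}
\mu(y)=\sum_{\gamma\in N}f(\gamma^{-1}y)\,\gamma\mu_0
\end{equation*}
is an equivariant rational map $Y\dashrightarrow M'\oplus M'$ with $\mu(y_0)=\mu_0$.

The projection ${\proj}V_{a,a}\backslash{\proj}V''\to Y$ is the $N$-linearized vector bundle $\mathcal{V}=V''\otimes{\sheaf}_Y(1)$.
Over an invariant affine neighborhood of $y_0$, the spaces $L_{\mu(y)}$ define an invariant subbundle $\mathcal{L}\subset\mathcal{V}$.
It has an invariant complement, as $N$ is finite.
So $\mathcal{V}\to\mathcal{V}/\mathcal{L}$ is an $N$-linearized vector bundle of rank $8$.
By \eqref{eqn: linear} the six equations of $Z$ are affine-linear on its fibers,
and their linear parts are independent on the fiber through $[w_0]$.
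Since ${\proj}Z$ is irreducible, it is birational to an invariant affine subbundle of rank $2$ over an open set of $\mathcal{V}/\mathcal{L}$.
Applying the no-name lemma to this subbundle and then to $\mathcal{V}/\mathcal{L}\to Y$, we obtain
\begin{equation*}
{\proj}V_{a,a}/{\aut}(Q)\sim{\proj}Z/N\sim{\C}^{4a-6}\times(Y/N).
\end{equation*}
Moreover, \eqref{eqn: no-name} for the two projections of $Y\times{\proj}V_{1,1}$ gives
\begin{equation*}
{\C}^3\times(Y/N)\sim{\C}^{\dim Y}\times({\proj}V_{1,1}/N).
\end{equation*}

\begin{lemma}
The quotient ${\proj}V_{1,1}/N$ is rational.
\end{lemma}

\begin{proof}
The involution $\iota$ acts on $U\otimes U$ as a reflection.
Let $J\subset\wt{N}$ be the subgroup generated by its conjugates.
By the Chevalley--Shephard--Todd theorem, the $J$-invariants form a polynomial ring.
In $\wt{N}/J$ the two commuting factors $\wt{O}$ become identified, so this group is abelian.
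We can therefore choose homogeneous generators of the polynomial ring which are eigenvectors for $\wt{N}/J$.
Then ${\proj}V_{1,1}/N$ is the quotient of ${\C}^4$ by a diagonal action of ${\C}^{\times}\times(\wt{N}/J)$, and (R2) applies.
\end{proof}

The proofs of Theorems \ref{main} and \ref{main aut} are now complete.

\section{Reducible representations}\label{sec: reducible}

We write $P_{a,b}={\proj}V_{a,b}$.
Decompose a representation of ${\SLSL}\times({\C}^{\times})^k$ into irreducible summands,
and apply (R3) to the torus which rescales them.
This reduces Theorem \ref{main all} to the rationality of $\Pi/G$ for every product
\begin{equation*}
\Pi=P_{a_1,b_1}\times\cdots\times P_{a_n,b_n}.
\end{equation*}
For the same reason, in proving that a quotient is rational we may always replace a factor
${\proj}(\bigoplus E_i)$ by $\prod{\proj}E_i$ when the $E_i$ are subrepresentations. We call this \textit{splitting}.

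Some products are dealt with directly in \S\ref{ssec: small}.
By Lemma \ref{almost free} (1), any other product has either a factor on which $G$ acts almost freely (\S\ref{ssec: free})
or a factor $P_{2,2}$ (\S\ref{ssec: (2,2)}).

\subsection{Small factors}\label{ssec: small}

\begin{lemma}\label{small}
The quotient $\Pi/G$ is rational in each of the following cases:
\begin{enumerate}
\item $a_ib_i=0$ for all $i$;
\item one of $P_{1,1}$, $P_{1,3}$, $P_{3,1}$ is a factor;
\item both $P_{1,0}$ and $P_{0,1}$ are factors;
\item one of $P_{1,2}$, $P_{2,1}$ is a factor.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we have a product of two quotients covered by (R1).
In (2) the open orbit of $P_{1,1}$, or Lemma \ref{(1,3)}, reduces the group to $\Delta{\PGL}_2$, and (R1) applies again.
In (3) a point of $P_{1,0}\times P_{0,1}$ is a slice whose group is a Borel subgroup, and we use (R2).

For (4), the graphs of maps of degree $2$ form an open orbit in $P_{1,2}$.
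The graph of $z\mapsto z^2$ has stabilizer ${\C}^{\times}\rtimes\langle s\rangle$, where ${\C}^{\times}$ acts diagonally
and $s$ exchanges the two homogeneous coordinates on each ${\proj}^1$ (cf.~\cite[Lemma 4.1]{Ma1}).
Every $V_{a,b}$ is a direct sum of stable subspaces, each spanned by a monomial and its image under $s$.
By splitting we are reduced to $({\proj}^1)^m$, on which ${\C}^{\times}$ rescales the coordinates and $s$ inverts them.
The quotient by ${\C}^{\times}$ is birationally a torus on which $s$ acts by inversion.
If $z_i$ are coordinates of this torus, $s$ acts by $-1$ on the functions $(1-z_i)/(1+z_i)$. Now use (R2).
\end{proof}

The following variant of the no-name lemma allows us to exchange factors.

\begin{lemma}\label{exchange}
Let $Y\subset X$ be a $(G,N)$-slice.
Suppose that a normal subgroup $N_0\subset N$ acts trivially on $Y$, and that $N/N_0$ acts almost freely.
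Let $E,E'$ be representations of ${\SLSL}$ which are isomorphic over $\wt{N}_0$.
Then for every irreducible $G$-variety $X'$,
\begin{equation*}
(X\times{\proj}E\times X')/{\SLSL}\sim(X\times{\proj}E'\times X')/{\SLSL}.
\end{equation*}
\end{lemma}

\begin{proof}
The space ${\Hom}_{\wt{N}_0}(E,E')$ is a representation of $N/N_0$ which contains an isomorphism.
By the no-name lemma there is an equivariant rational map from $Y$ to this space whose general value is an isomorphism.
It identifies $Y\times{\proj}E$ with $Y\times{\proj}E'$ birationally and $\wt{N}$-equivariantly.
\end{proof}

\subsection{The case of an almost free factor}\label{ssec: free}

Suppose that $G$ acts almost freely on a factor $P_{a,b}$. Then $a,b\geq1$; we do not assume $a\leq b$.
We use Lemma \ref{exchange} with $Y=X=P_{a,b}$, $N=G$ and $N_0=1$.
Over the center of ${\SLSL}$, each irreducible representation is a multiple of one of $V_{0,0}$, $V_{1,0}$, $V_{0,1}$, $V_{1,1}$.
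After splitting, we may therefore assume that the other factors are copies of $P_{1,0}$, $P_{0,1}$, $P_{1,1}$.
In view of Theorem \ref{main}, Lemma \ref{small} and symmetry, only $\Pi=P_{a,b}\times(P_{1,0})^m$ with $m\geq1$ is left.
The no-name lemma for the bundle $V_{1,0}\otimes{\sheaf}_{P_{1,0}}(1)$ on $P_{a,b}\times P_{1,0}$ reduces this to $m=1$.
So we need the following.

\begin{lemma}
Let $\mathbb{B}\subset{\PGL}_2$ be a Borel subgroup and $H=\mathbb{B}\times{\PGL}_2$.
Then $P_{a,b}/H$ is rational for all $a,b\geq1$.
\end{lemma}

\begin{proof}
Choose coordinates $[X_1,Y_1]$ on the first ${\proj}^1$ so that $\mathbb{B}$ preserves the line spanned by $\partial=\partial/\partial X_1$.
The surjection $\partial^{a-1}\colon V_{a,b}\to V_{1,b}$ identifies $P_{1,b}$ with ${\proj}(V_{a,b}/\Ker\partial^{a-1})$, equivariantly for $H$.
Thus $P_{a,b}$ is birationally the projectivization of an $H$-linearized vector bundle over $P_{1,b}$,
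namely the inverse image in $V_{a,b}$ of the tautological line, twisted by the dual of that line.

Let $F$ be the variety of flags $F_1\subset F_2\subset V_b$ with $\dim F_i=i$.
Sending $X_1f+Y_1g$ to ${\C}f\subset{\C}f+{\C}g$ makes an open set of $P_{1,b}$ a principal $\mathbb{B}$-bundle over $F$.
Hence $P_{1,b}/H\sim F/{\PGL}_2$, and the two actions have isomorphic general stabilizers.

For $b=1$ or $2$, the group ${\PGL}_2$ has an open orbit in $F$, with stabilizer a Borel subgroup or $K$ respectively.
Then $P_{a,b}/H$ is the quotient of a projectivized representation of that stabilizer, and (R2) applies.

For $b\geq3$ it suffices, by the no-name lemma, to see that ${\PGL}_2$ acts almost freely on $F$ with rational quotient.
Note that $F$ is the projectivized tangent bundle of ${\proj}V_b$.
For $b\geq5$ the action on ${\proj}V_b$ is almost free, and we use the no-name lemma and (R1).
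For $b=3$ there is an open orbit in ${\proj}V_3$.
Its stabilizer ${\Sym}_3$ acts faithfully on the fiber ${\proj}({\lie})$, and we use (R4).
For $b=4$ we view $F$ as the projectivized universal subbundle over ${\Gr}(1,{\proj}V_4)\sim P_{1,4}/({\PGL}_2\times1)$.
This bundle is ${\PGL}_2$-linearized.
The action on its base is almost free by Lemma \ref{almost free} (1), with rational quotient by Theorem \ref{main}.
\end{proof}

\subsection{The case of a factor $P_{2,2}$}\label{ssec: (2,2)}

We may now assume that $\Pi=P_{2,2}\times\Pi'$, where each factor of $\Pi'$ is of the form $P_{d,0}$, $P_{0,d}$ or $P_{2,2}$.
The diagonal matrices form a $(G,N_1)$-slice ${\proj}^2\subset P_{2,2}$, and the kernel of the action of $N_1$ on it is $\Delta K$.
We apply Lemma \ref{exchange} with $N_0=\Delta K$.

For odd $d$, the representations $V_{d,0}$ and $V_{0,d}$ are multiples of $V_{1,0}$ and $V_{0,1}$ over $\wt{N}_0$.
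If both kinds occur in $\Pi'$, we are done by splitting and Lemma \ref{small} (3).
So by symmetry we assume that no $P_{0,d}$ with $d$ odd occurs.
When both degrees are even, the three nontrivial characters of $\Delta K$ have equal multiplicities in $V_{a,b}$,
because $\Delta O$ permutes them.
So over $\wt{N}_0$ such a representation is a sum of copies of $V_{0,0}$ and $V_{2,0}$.
After exchanging and splitting, $\Pi'$ becomes a product of copies of $P_{1,0}$ and $P_{2,0}$.

The second ${\PGL}_2={\rm SO}_3$ then acts only on $P_{2,2}$.
The map $x\mapsto x\,{}^tx$ identifies the quotient by this action with the space ${\proj}(V_4\oplus V_0)$ of symmetric matrices. Hence
\begin{equation*}
\Pi/G\sim({\proj}(V_4\oplus V_0)\times\Pi')/{\PGL}_2,
\end{equation*}
which is rational by (R1). This proves Theorem \ref{main all}.

\end{document}
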